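# Koebe uniformization of metric spheres of finite area

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every metric 2-sphere of finite Hausdorff 2-measure has a weakly $4/\pi$-quasiconformal parametrization by the Riemann sphere in which every fiber is a point or a closed round disk. In particular, the parametrization is injective over the complement of a countable set. Koebe's circle domain conjecture is a special case of the construction.

## 1. Introduction

A *metric sphere* is a metric space $S$ homeomorphic to $\hat{\mathbb C}$ with $\mathcal H^2(S)<\infty$. A map $h:\hat{\mathbb C}\to S$ is *weakly $K$-quasiconformal* if it is continuous, surjective and monotone (its fibers are connected), and $\operatorname{mod}\Gamma\le K\operatorname{mod}h\Gamma$ for every curve family $\Gamma$.

**Known results.** Rajala [Ra] proved that a metric plane of locally finite area is quasiconformally homeomorphic to a planar domain exactly when it is *reciprocal*. Romney [Ro] found the sharp constants, and Ikonen [I] extended the theorem to surfaces of arbitrary topology.

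Without reciprocity, the best result is due to Ntalampekos and Romney [NR2], following [MW, NR1]: every metric sphere has a weakly $4/\pi$-quasiconformal parametrization. See the survey [N2]. That theorem does not control the number or the shape of the nontrivial fibers, and a weakly quasiconformal map can collapse uncountably many continua.

Controlling the fibers includes Koebe's conjecture of 1908, that every planar domain is conformally equivalent to a circle domain. Koebe proved the finitely connected case, He and Schramm the countably connected case [HS], and Schramm the case of uniformly fat complementary components [S]. There are versions for packings with square-summable diameters [N1] and for cofat domains in upper Ahlfors regular spheres [LR1]. A solution of the planar conjecture was announced by OpenAI in 2026, as reported in [LR2].

**The new result.**

**Theorem A.** *Every metric sphere $S$ has a weakly $4/\pi$-quasiconformal parametrization $h:\hat{\mathbb C}\to S$ all of whose fibers are points or closed round disks. More precisely, if $S$ has a weakly $K$-quasiconformal parametrization, then it has one with such fibers and the same $K$.*

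Thus every metric sphere is the Riemann sphere with countably many disjoint round disks collapsed. To my knowledge, even the existence of a weakly quasiconformal parametrization with only countably many nontrivial fibers is new. The constant $4/\pi$ is optimal [Ra, Example 2.2]. Infinitely many disks may be necessary, as one sees by collapsing a sequence of disjoint disks converging to a point.

**Corollary B.** *Every domain in $\hat{\mathbb C}$ is conformally equivalent to a circle domain.*

I claim no priority for Corollary B. I have not been able to consult the announced proof and use no result from it. Its methods may overlap with those below, particularly in the use of random paths and compatible test functions. Unlike a planar domain, a general metric sphere need not contain any open set carrying a conformal structure.

**Method.** A non-reciprocal surface has too many curves, so we discard some. Each time we construct a potential, we keep only the random curves along which it is absolutely continuous. The main step, Proposition 6, is an exact duality for every such restricted family, with potentials allowed to have square-summable jumps. Alternating between the two directions of a quadrilateral gives a uniformization with square fibers (Theorem 9). Two limiting arguments then produce disks.

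The weights come from Schramm's transboundary modulus, and Lemma 10 adapts his convergence argument [S]. Conjugate potentials on metric surfaces come from [Ra], and duality with measures on curves from [ADS]. Lemma 4 adapts the coarea argument of [EIR]. Section 4 draws on Shlyk's splicing of curves [Sh] and on the proof of the Krein–Šmulian theorem; compare also [EP].

**Conventions.** We write $|E|$ for Lebesgue measure in $\mathbb R$ or $\mathbb C$, and $B(E,\varepsilon)$ for the open $\varepsilon$-neighborhood of $E$. A continuum may be a point. For a set-valued map $F$, put $F(E)=\bigcup_{x\in E}F(x)$ and $F^{-1}(E)=\{x:F(x)\cap E\ne\emptyset\}$.

Weighted length is a Borel function on continua of finite length, by Gołąb's theorem and a monotone class argument. Images of Borel sets are analytic. Measurable choices are made with the Jankov–von Neumann theorem.

## 2. Charts

By [NR1, Section 7] and [HKST, Chapter 7], a continuous monotone surjection $h$ is weakly $K$-quasiconformal if and only if some $G\in L^2$ satisfies
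$$\varphi\circ h\in W^{1,2},\qquad |\nabla(\varphi\circ h)|\le G\ \text{ a.e.},\qquad \int_{h^{-1}(E)}G^2\le K\mathcal H^2(E) \tag{1}$$
for all 1-Lipschitz $\varphi:S\to\mathbb R$ and all Borel $E\subset S$. Fix a weakly $K$-quasiconformal $h_0:\hat{\mathbb C}\to S$. By [NR2], one exists with $K=4/\pi$.

**Lemma 1.** *Let $J$ be a continuum of finite length and $m$ a finite Borel measure on $J$. Let $F$ be a set-valued map into a metric space with $\operatorname{diam}F(J')\le m(J')$ for every arc or point $J'\subset J$. Then $\mathcal H^1_\infty(F(E))\le m(E)$ for Borel $E\subset J$.*

*Proof.* The continuum $J$ is locally arcwise connected. A relatively open set therefore has countably many components $V_j$, and $\operatorname{diam}F(V_j)\le m(V_j)$. Now use outer regularity. ∎

For a function $\varphi$, let $L_t(\varphi)=\varphi^{-1}(t)$. Let $\Sigma_t(\varphi)$ be the union of the nondegenerate components of $L_t(\varphi)$.

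**Lemma 2.** *There are disjoint Borel sets $R_i\subset S$, with union $R$, and uniformly bi-Lipschitz charts $\psi_i:R_i\to\mathbb C$ with the following properties. Let $\mu$ and $\lambda$ be Euclidean area and length in these charts, extended by zero off $R$, and compute gradients in the charts.*

*(a) There is a bounded Borel function $\kappa$ with $\kappa^2\mu\le K\mathcal H^2$, such that $|\nabla\varphi|\le\kappa$ $\mu$-a.e. for every 1-Lipschitz $\varphi$.*

*(b) Any $x,y\in R_i$ are joined by a curve of length at most $C_i\,d(x,y)$.*

*(c) For Lipschitz $\varphi$ and a.e. $t$, the sets $\Sigma_t(\varphi)$ and $R\cap L_t(\varphi)$ agree up to an $\mathcal H^1$-null set.*

*Proof.* By [LW, Proposition 4.3], almost all of $\mathbb C$ is covered by countably many compact sets on which $h_0$ is Lipschitz and, uniformly,
$$d(h_0z,h_0z')=s_z(z-z')+o(|z-z'|),$$
where $s_z$ is a seminorm. The minimal weak upper gradient of $h_0$ is $\|s_z\|$. The area formula and (1) give $\|s_z\|^2\le K\,\mathrm{Jac}(s_z)$ a.e. So $s_z$ is either zero or a norm of bounded eccentricity.

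Let $G_0\in L^2$ be a genuine upper gradient of $h_0$. Cover almost all of $\{s_z\ne0\}$ by bounded Borel sets $\Omega_i$ on which the maximal function $MG_0$ is bounded and $h_0$ multiplies distances by a constant $c_i$, up to a factor $C(K)$. Put $\Omega=\bigcup\Omega_i$ and
$$R_i=h_0(\Omega_i)\setminus\bigcup_{j<i}h_0(\Omega_j),\qquad \psi_i=c_i(h_0|\Omega_i)^{-1},\qquad \kappa(h_0z)=\|s_z\|/c_i .$$
The area formula gives (a). Averaging over a pencil of arcs from $z$ to $z'$ gives an arc with $\int G_0\le C|z-z'|(MG_0(z)+MG_0(z'))$. This proves (b).

For (c), let $T_t=L_t(\varphi\circ h_0)$. By the Sobolev coarea formula [MSZ], for a.e. $t$ we have $\mathcal H^1(T_t\setminus\Omega)=0$ and $\int_{T_t}(1+G_0)\,d\mathcal H^1<\infty$. The set $\Sigma_t(\varphi)$ is covered by the images of the countably many nondegenerate components of $T_t$. Lemma 1 therefore gives $\mathcal H^1(\Sigma_t(\varphi)\setminus R)=0$.

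Comparing the Sobolev and BV coarea formulas shows that, for a.e. $t$, the set $T_t$ agrees up to a null set with the essential boundary of $\{\varphi\circ h_0>t\}$. By [ACMM] it is, up to a null set, a countable union of Jordan curves contained in $T_t$. The image of each curve is a point or lies in $\Sigma_t(\varphi)$. Since $h_0$ is Lipschitz on each $\Omega_i$, this gives the other inclusion. ∎

## 3. Potentials

In Sections 3–5, $X\subset S$ is a closed Jordan region with $\mu(\partial X)=0$. Its boundary is divided into four consecutive arcs $A_0,B_0,A_1,B_1$. Balls and level sets are taken in $X$. Lemma 2(c) remains true in $X$, since $\lambda(L_t(\varphi)\cap\partial X)=0$ for a.e. $t$.

Let $H=L^2(X,\mu)\oplus\ell^2(X)$. A *weight* is a nonnegative element $\rho=(g,a)$ of $H$, with $g$ Borel. It defines a measure
$$\ell_\rho(E)=\int_Eg\,d\lambda+\sum_{x\in E}a(x).$$

An *interval function* on a compact set $Y\subset X$ is a map $w(x)=[w^-(x),w^+(x)]\ne\emptyset$ with compact graph. It maps continua to intervals. Put $a_w=w^+-w^-$ and $L_t(w)=\{x:t\in w(x)\}$. The points with $a_w>0$ are its *jumps*. Outside $Y$ we set $w=\emptyset$ and $a_w=0$.

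An interval function on a closed Jordan region $Y\subset X$ is a *potential* if the following hold.

1. Its nonempty level sets are nondegenerate continua.
2. There is a Borel set $D_w\subset R\cap Y$ of non-jump points, of full $\mu$-measure in $Y$, such that $w|D_w$ is everywhere differentiable in the charts. Moreover $\sigma(w):=(|\nabla w|,a_w)\in H$.
3. For each $\mu$-null set $Z$, we have $\mathcal H^1(L_t(w)\cap Z)=0$ for a.e. $t$.

Define $D_w$ and $\sigma(w)$ in the same way for Lipschitz $w$. For both kinds of function, the Euclidean coarea formula gives
$$\int\ell_\rho(L_t(w))\,dt=\langle\rho,\sigma(w)\rangle. \tag{2}$$

Let $Z_w$ be the set of non-jump points in $Y\setminus D_w$. We say that $w$ is *absolutely continuous (AC) on $E$* if $|w(E\cap Z_w)|=0$. This property holds for points and passes to subsets and countable unions. If $w$ is AC on a Borel set $E$ with $\lambda(E)<\infty$, then
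$$|w(E)|\le\int\#(E\cap L_t(w))\,dt\le\ell_{\sigma(w)}(E). \tag{3}$$
Indeed, $D_w$ splits into countably many pieces on which $w$ has Lipschitz constant at most $|\nabla w|+\varepsilon$ in the chart.

Two such functions $w,w'$ are *compatible* if the rectangle-valued map $(w,w')$ sends every $\mu$-null set containing no common jump to a null set of the plane. In that case each is AC on a.e. level set of the other, by Fubini's theorem. The Euclidean area formula also gives
$$\int_{\mathbb C}\#\big(E\cap(w,w')^{-1}(z)\big)\,dz=\int_E|\nabla w\wedge\nabla w'|\,d\mu+\sum_Ea_wa_{w'}. \tag{4}$$
A potential is compatible with itself and, by condition 3, with every Lipschitz function.

An interval function $w:X\to[0,1]$ *runs from $F_0$ to $F_1$* if $0\in w(x)$ on $F_0$ and $1\in w(x)$ on $F_1$. If $w$ runs between two opposite sides, then each of its level sets meets the other two sides.

**Lemma 3.** *Let $w$ run between disjoint continua $F_0$ and $F_1$. There is an interval function $\tilde w$ running between them, with connected level sets, such that $\tilde w(x)\subset w(x)\cup N$ for all $x$ and some countable set $N$. In particular $a_{\tilde w}\le a_w$.*

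*Proof.* Let $C_t$ be the component of $\{w^-\le t\}$ containing $F_0$. Put
$$w_1^-(x)=\min\{t:x\in C_t\},\qquad w_1^+=\max(w^+,w_1^-).$$
Then $\{w_1^-\le t\}=C_t$. If $w^+<s$ on a connected open set $V$, then for each $t\ge s$ the set $V$ is contained in $C_t$ or disjoint from it. It follows that $w_1^+$ is upper semicontinuous, and that $w_1$ is locally constant wherever $w_1^->w^+$. Elsewhere $w_1(x)\subset w(x)$.

Apply the symmetric operation to $w_1$, using the component $D_t$ of $\{w_1^+\ge t\}$ that contains $F_1$. Call the result $\tilde w$. Then $\{\tilde w^+\ge t\}=D_t$, and for $t<1$,
$$\{\tilde w^-\le t\}=\bigcap_{s>t}\overline{C_s\cup(X\setminus D_s)}.$$
Every component of $X\setminus D_s$ meets $C_s$. Otherwise its closure would lie in $\{w_1^+\ge s\}$ and meet $D_s$, which is impossible. So the displayed set is a continuum. Since $X$ is unicoherent, its intersection $L_t(\tilde w)$ with $D_t$ is connected. ∎

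If $w$ already has connected level sets, we take $\tilde w=w$.

**Lemma 4.** *Let $\mathcal A$ be a family of potentials. Let $u$ run between opposite sides of $X$, and let $\rho=(g,a)$ be a weight with $a_u\le a$. Suppose that for each $w$ that is Lipschitz or in $\mathcal A$ there are measures $m_t$ such that*

- *for a.e. $t$, $\operatorname{diam}u(J)\le m_t(J)$ for all continua $J\subset L_t(w)$;*
- *$\int m_t(E)\,dt\le\langle1_E\rho,\sigma(w)\rangle$ for all Borel $E$.*

*Then $\tilde u$ is a potential, it is compatible with every member of $\mathcal A$, and $\sigma(\tilde u)\le\rho$.*

*Proof.* For a.e. $t$ the set $\Sigma_t(w)$ has finite length and hence countably many components. Lemmas 1 and 3 give
$$|\tilde u(E)|\le m_t(E)\quad\text{for Borel }E\subset\Sigma_t(w). \tag{5}$$

*A ball estimate.* Put $m=g\mu$ and $\varphi=d(x,\cdot)$. The level sets of $\tilde u$ have diameter bounded below. So if $r$ is below a fixed threshold, each level set meeting $B(x,r)$ leaves $\bar B(x,2r)$.

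If a closed subset of $X$ separates two points, then one of its components does, and no single point separates $X$. Such a level set therefore meets $\Sigma_s(\varphi)$ for all $s\in(r,2r)$. Integrating (5) in $s$ gives
$$r\,|\tilde u(B(x,r))|\le C\,m(B(x,2r)). \tag{6}$$

*Condition 3.* Let $X'$ be the set of $x$ such that $m(B(x,10r))\le10^3m(B(x,r))$ for arbitrarily small $r$. Given an open set $U$, choose disjoint balls $B_j\subset U$ of this kind, with radii $r_j<\delta$, such that the balls $5B_j$ cover $X'\cap U$. By (6),
$$\sum_jr_j|\tilde u(5B_j)|\le C\,m(U).$$
Letting $\delta\to0$ and using Fatou's lemma, we get $\int^*\mathcal H^1(L_t(\tilde u)\cap X'\cap U)\,dt\le Cm(U)$.

The set $X\setminus X'$ is a countable union of sets on which $m(B(x,r))=O(r^3)$ uniformly. Cover one of them by balls centered in it, with $r_j<\delta$ and $\sum r_j^2\le C\mathcal H^2(X)+1$. By (6), $\sum r_j|\tilde u(B_j)|=O(\delta)$. So $X\setminus X'$ has zero length in a.e. level set. Condition 3 follows by outer regularity of $m$.

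*Differentiability.* At $\mathcal H^2$-a.e. $x$ we have $m(B(x,r))=O(r^2)$. If such an $x$ lies in $R_i\cap\operatorname{int}X$, then (6) and Lemma 2(b) show that $\tilde u|R_i$ is pointwise Lipschitz at $x$. Stepanov's theorem provides $D_{\tilde u}$.

*The gradient bound.* Let $e$ be a unit vector, and let $\varphi$ be a Lipschitz extension of $e\cdot\psi_i$. If $(\tilde u,\varphi)$ is injective on a Borel set $E\subset D_{\tilde u}\cap R_i$, then Lemma 2(c) and (5) give
$$\int_E|\nabla\tilde u\wedge e|\,d\mu=\int|\tilde u(E\cap L_t(\varphi))|\,dt\le\int m_t(E)\,dt\le\int_Eg\,d\mu .$$
The set where $\nabla\tilde u\wedge e\ne0$ is a countable union of such sets $E$. Using a countable dense set of directions, we obtain $|\nabla\tilde u|\le g$ a.e.

*Compatibility.* Let $w\in\mathcal A$, and let $Z$ be a $\mu$-null Borel set containing no jump of $w$. By (5), $|(\tilde u,w)(Z)|\le\int m_t(Z)\,dt=0$. The countably many points where only $w$ jumps also have null image. ∎

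## 4. Duality

Fix a finite family $\mathcal A$ of pairwise compatible potentials. A *plan* for $\mathcal A$ is a random continuum $\Lambda\subset X$ with two properties.

- Almost surely, $\mathcal H^1(\Lambda\setminus R)=0$ and every $w\in\mathcal A$ is AC on $\Lambda$.
- There is $\sigma(\Lambda)\in H$, the *load*, with $\mathbb E\,\ell_\rho(\Lambda)=\langle\rho,\sigma(\Lambda)\rangle$ for all weights $\rho$.

The $\ell^2$ part of the load is $x\mapsto\mathbb P(x\in\Lambda)$. Loads of random subsets of plans are defined in the same way.

The class of plans is closed under taking random subcontinua, conditioning on events of positive probability, and finite mixtures. If $w$ is Lipschitz or in $\mathcal A$, and $t$ has bounded density, then any random continuum in $L_t(w)$ is a plan. This follows from (2), Lemma 2(c) and compatibility.

**Lemma 5.** *If a plan $\Lambda$ joins $A_0$ to $A_1$, there is a potential $v$ running from $B_0$ to $B_1$, compatible with $\mathcal A$, with $\sigma(v)\le\sigma(\Lambda)$.*

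*Proof.* Let $O$ be the union of the components of $X\setminus\Lambda$ that meet $B_0$, and let $O'$ be the union of the others. Both sets are open, and $O\cap B_1=\emptyset$. By Fatou's lemma,
$$v(x)=[\,\mathbb P(x\in O'),\ 1-\mathbb P(x\in O)\,]$$
is an interval function running from $B_0$ to $B_1$, with $a_v(x)=\mathbb P(x\in\Lambda)$. Every continuum $J$ satisfies $\operatorname{diam}v(J)\le\mathbb P(J\cap\Lambda\ne\emptyset)$.

Let $w$ be Lipschitz or in $\mathcal A$, so that $w$ is a.s. AC on $\Lambda$. Put $m_t(E)=\mathbb E\,\#(\Lambda\cap L_t(w)\cap E)$. By (3), $\int m_t(E)\,dt\le\langle1_E\sigma(\Lambda),\sigma(w)\rangle$. Apply Lemma 4 and replace $v$ by $\tilde v$. ∎

**Proposition 6.** *Let $\rho$ be a weight with $\mathbb E\,\ell_\rho(\Lambda)\ge1$ for every plan joining $A_0$ to $A_1$, and let $0<\varepsilon<1$. There is a potential $u$ running from $A_0$ to $A_1$, compatible with $\mathcal A$ and a.s. AC on every plan, with*
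$$\|\sigma(u)\|\le\frac{\|\rho\|+\varepsilon}{1-\varepsilon}.$$

Let $\hat X$ be $X$ together with two isolated points named $A_0$ and $A_1$. Its elements are *terminals*. We also view them as subsets of $X$, namely points and sides.

A *link* is a random triple $(\Lambda,\xi,\eta)$ in which $\Lambda$ is a plan meeting the terminals $\xi$ and $\eta$. Let $\Lambda^\circ$ be $\Lambda$ with its point terminals removed. For a fixed weight $\rho$, the *cost* of the link is $\mathbb E\,\ell_\rho(\Lambda^\circ)$. Its *terminal law* is the law of $(\xi,\eta)$.

**Lemma 7 (splicing).** *Suppose that links with $\sup_n\|\sigma(\Lambda_n^\circ)\|<\infty$ have terminal laws converging weakly to $\pi$ and costs converging to $c$. Then there are links whose terminal laws converge to $\pi$ in total variation and whose costs have upper limit at most $c$.*

*Proof.* Replace $\Lambda_n$ by an arc or point in it that goes from $\xi_n$ to $\eta_n$. Parametrize it at constant speed by $\gamma_n:[0,1]\to X$. The expected lengths are bounded, so the laws are tight. By Skorokhod's theorem we may assume, along a subsequence, that $(\gamma_n,\xi_n,\eta_n)\to(\gamma,\xi,\eta)$ almost surely, with uniform convergence of the paths.

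On the event that a point terminal of the limit lies in the other terminal, we use that point as the new continuum, at no cost. The construction below takes place on the complementary event. Fix $\varepsilon>0$ and put $\varepsilon_k=2^{-|k|}\varepsilon$ for $k\in\mathbb Z$.

*Cuts.* Apply Lemma 3 to Lipschitz functions and use the Lindelöf property. This gives a countable family $\Phi$ of continuous functions with connected level sets, such that any $x\ne y$ satisfy $\varphi(x)<1/3$ and $\varphi(y)>2/3$ for some $\varphi\in\Phi$. Let $t$ be uniform in $[1/3,2/3]$ and independent of the paths. Each $L_t(\varphi)$ is a plan whose load has no $\ell^2$ part.

Suppose first that $\xi$ and $\eta$ are points. Let $[0,T_0]$ and $[T_1,1]$ be the maximal initial and final intervals on which $\gamma$ is constant. Depending only on $\gamma$, choose disjoint closed intervals $I_k\subset(T_0,T_1)$ and functions $\varphi_k\in\Phi$, for $k\in\mathbb Z$, as follows. The intervals are in increasing order and tend to $T_0$ and $T_1$ as $k\to-\infty$ and $k\to+\infty$. The function $\varphi_k\circ\gamma$ is below $1/3$ at the left end of $I_k$ and above $2/3$ at the right end.

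Let $\tau_{n,k}$ be the first time in $I_k$ at which $\varphi_k\circ\gamma_n=t$, or the left end of $I_k$ if there is none. Define $\tau_k$ likewise for $\gamma$. The first hitting time of a level is monotone in the level, so it has only countably many discontinuities. Hence almost surely $\tau_{n,k}\to\tau_k$, and $\gamma_n(\tau_{n,k})\in L_t(\varphi_k)$ for large $n$. Define the *pieces*
$$P_{n,k}=\gamma_n\big((\tau_{n,k},\tau_{n,k+1}]\big).$$

If $\xi$ is a side, omit the cuts with $k\le0$, and let $P_{n,0}$ begin at $\gamma_n(0)$ and include it. If $\eta$ is a side, omit the cuts with $k\ge1$, and let $P_{n,0}$ end at $\gamma_n(1)$. When both are sides, no cuts are needed.

Declare the pieces empty if a terminal of $\gamma_n$ and its limit lie in different components of $\hat X$, or if there are cuts and $\gamma_n$ is constant. Almost surely this happens for only finitely many $n$. For each $n$, the pieces are disjoint subsets of $\Lambda_n^\circ$.

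*Connectors.* At cut $k$, let $C_k$ be the component of $L_t(\varphi_k)\cap\bar B(\gamma(\tau_k),r_k)$ containing $\gamma(\tau_k)$. Since $L_t(\varphi_k)$ is locally connected, $C_k$ contains $\gamma_n(\tau_{n,k})$ for large $n$.

Discard an event of probability at most $\varepsilon_k$, so that $\varphi_k$ ranges over a finite set. The load of $C_k$ then has no $\ell^2$ part and is dominated by a fixed $L^2$ function. Its integral $\mathbb E\lambda(C_k)$ tends to zero with $r_k$. So we can fix $r_k\le\varepsilon_k$ with $\|\sigma(C_k)\|\le\varepsilon_k$.

*Choice of pieces.* Along a subsequence, $\sigma(\Lambda_n^\circ)\rightharpoonup\sigma_\infty$ and $\sigma(P_{n,k})\rightharpoonup\sigma_k$ weakly for every $k$. Then $\sum_k\sigma_k\le\sigma_\infty$ and $\langle\rho,\sigma_\infty\rangle\le c$.

Discard a further event of probability at most $\varepsilon_k$ and choose $N_k\ge|k|$ so that, for all $n\ge N_k$, the ends of $P_{n,k}$ lie in the adjacent connectors or side terminals. By Mazur's lemma there is a random index $n_k\ge N_k$, independent of everything else, with
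$$\|\sigma(P_{n_k,k})-\sigma_k\|\le\varepsilon_k.$$

Off the discarded events, let $\Lambda$ be the union of the pieces $P_{n_k,k}$, the connectors and the point terminals. The pieces and connectors converge to the point terminals as $k\to\pm\infty$, so $\Lambda$ is a continuum meeting $\xi$ and $\eta$. Apart from those points, it is a countable union of subsets of plans, so it has the first property of a plan.

The load of $\Lambda^\circ$ is at most $\sigma_\infty$ plus a vector of norm $O(\varepsilon)$. The discarded events have total probability $O(\varepsilon)$. Condition on their complement and let $\varepsilon\to0$. ∎

A *tube* is a pair of continuous functions $\alpha\le\beta$ on $\hat X$. It is *$\rho$-feasible* if every link satisfies
$$\mathbb E[\alpha(\eta)-\beta(\xi)]\le\mathbb E\,\ell_\rho(\Lambda^\circ).$$

**Lemma 8 (narrowing).** *Let $(\alpha,\beta)$ be feasible for $\rho=(g,a)$, let $\omega\ge a$ be continuous on $X$, and let $\varepsilon>0$. There are a weight $e$ with $\|e\|\le\varepsilon$ and continuous functions $\alpha\le\alpha'\le\beta'\le\beta$, unchanged at the two side terminals, such that $\beta'-\alpha'\le\omega$ on $X$ and $(\alpha'-\varepsilon,\beta')$ is $(\rho+e)$-feasible.*

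*Proof.* Put $\Delta=(\beta-\alpha-\omega)^+$ on $X$ and $\Delta=0$ at the side terminals. For $\chi\in C(\hat X,[0,1])$ put
$$\alpha_\chi=\alpha+\chi\Delta,\qquad\beta_\chi=\beta-(1-\chi)\Delta .$$
For a law $\pi$ on $\hat X^2$ with marginals $\nu_0,\nu_1$, define
$$\Psi(\pi)=\inf_\chi\int[\alpha_\chi(\eta)-\beta_\chi(\xi)]\,d\pi=\int\alpha\,d\nu_1-\int\beta\,d\nu_0+\int\Delta\,d(\nu_0\wedge\nu_1).$$

*Claim: a link with terminal law $\pi$ and cost $c$ satisfies $\Psi(\pi)\le c$.*

Let $\theta$ be the restriction of $\nu_0\wedge\nu_1$ to $\{\Delta>0\}$. Disintegrate the law of the link with respect to $\xi$, and form chains as follows. Start with the measure $\nu_0-\theta$ and follow a link. On arriving at $x$, continue along a fresh link from $x$ with probability $(d\theta/d\nu_1)(x)$, and otherwise stop.

Let $s_j$ be the starting measure of the $j$-th link. If $\sum_{j\le k}s_j\le\nu_0$, then the corresponding arrivals total at most $\nu_1$. Hence $\sum_{j=2}^{k+1}s_j\le\theta$. By induction, $\sum_js_j\le\nu_0$, and the junction points have total measure at most $\theta$.

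Thus almost every chain stops, and the laws of all links used sum to at most the original law. The stopping measure is at most $\nu_1-\theta$ and has the same mass, so it equals $\nu_1-\theta$.

Up to normalization, the union of a chain is a link of cost at most $c+\int a\,d\theta$. Feasibility gives
$$\int\alpha\,d(\nu_1-\theta)-\int\beta\,d(\nu_0-\theta)\le c+\int\omega\,d\theta ,$$
which is the claim.

Now let $M=(\max\beta-\min\alpha)/\varepsilon$. Let $\mathcal D$ be the closure of the set of pairs $(\pi,c)$ arising from links with $\|\sigma(\Lambda^\circ)\|\le M$, using the weak topology on laws. It is compact and convex. The function $\Psi$ is continuous in total variation, so Lemma 7 and the claim give $\Psi(\pi)\le c$ throughout $\mathcal D$.

By the minimax theorem, a single $\chi$ satisfies $\int[\alpha_\chi(\eta)-\beta_\chi(\xi)]\,d\pi\le c+\varepsilon$ on $\mathcal D$. By the choice of $M$, *every* link then satisfies
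$$\mathbb E[\alpha_\chi(\eta)-\beta_\chi(\xi)]-\varepsilon\le\langle\rho,\sigma(\Lambda^\circ)\rangle+\varepsilon\|\sigma(\Lambda^\circ)\|=\max_e\,\langle\rho+e,\sigma(\Lambda^\circ)\rangle .$$
The maximum is over the weakly compact convex set of weights of norm at most $\varepsilon$. A second application of the minimax theorem gives one $e$ that works for all links. ∎

*Proof of Proposition 6.* Start with the tube equal to $(0,1)$ on $X$, to $(0,0)$ at the terminal $A_0$, and to $(1,1)$ at the terminal $A_1$. It is $\rho$-feasible by hypothesis.

Apply Lemma 8 repeatedly, with errors $\varepsilon_n$ summing to $\varepsilon$. If $\rho_n=(g_n,a_n)$ is the current weight, use
$$\omega_n(x)=\sup_y\,\big(a_n(y)-n\,d(x,y)\big).$$
The weights increase to some $\rho'=(g',a')$ with $\|\rho'\|\le\|\rho\|+\varepsilon$. Since $a'\in\ell^2$ is upper semicontinuous, $\limsup\omega_n\le a'$.

The functions $\beta_n$ decrease, and the functions $\alpha_n+\sum_{k<n}\varepsilon_k$ increase. So $u=[\lim\alpha_n,\lim\beta_n]$ is an interval function on $X$ with $a_u\le a'$, and every link satisfies
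$$\mathbb E[u^-(\eta)-u^+(\xi)]\le\mathbb E\,\ell_{\rho'}(\Lambda^\circ). \tag{7}$$
One-point links with a side terminal show that $u^-\le0$ on $A_0$ and $u^+\ge1-\varepsilon$ on $A_1$.

For every plan, almost surely all of its subcontinua $J$ satisfy
$$\operatorname{diam}u(J)\le\ell_{\rho'}(J). \tag{8}$$
Otherwise, condition on failure and select $J$ and $\xi,\eta\in J$ with $u^+(\eta)-u^-(\xi)>\ell_{\rho'}(J)$. Since $a_u\le a'$, we have $\xi\ne\eta$, and this link violates (7). The same argument proves (8) for all continua in a.e. level set of any function that is Lipschitz or in $\mathcal A$.

Divide $u$ and $\rho'$ by $1-\varepsilon$, and truncate $u$ to $[0,1]$. Lemma 4 applies with $m_t=\ell_{\rho'}|_{L_t(w)}$ and gives the potential $\tilde u$.

Finally, let $\Lambda$ be a plan. Almost surely $\Lambda\cap Z_{\tilde u}$ is the union of a countable set and an $\ell_{\rho'}$-null set. By (8) and Lemmas 1 and 3, $\tilde u$ is AC on $\Lambda$. ∎

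## 5. Uniformization with square fibers

**Theorem 9.** *Let $\mathcal A_0$ be a finite family of pairwise compatible potentials. There are a rectangle $\Pi$, a weight $\sigma=(g,a)$ and a continuous surjection $q:\Pi\to X$ with $q(\partial\Pi)\subset\partial X$ such that:*

*(i) each fiber $q^{-1}(x)$ is a closed axis-parallel square of side $a(x)\ge0$;*

*(ii) $|q^{-1}(E)|=\|1_E\sigma\|^2$ for Borel $E\subset X$;*

*(iii) $q$ satisfies (1) in the interior of $\Pi$;*

*(iv) the coordinates $u,v$ of $q^{-1}$ are potentials, compatible with each other and with $\mathcal A_0$, and $\sigma(u),\sigma(v)\le\sigma$.*

*Proof.* **Step 1: the alternating construction.** Suppose that $\mathcal A=\mathcal A_0\cup\{u_k,v_k:k<n\}$ is pairwise compatible. Let $m$ be the infimum of $\|\sigma(\Lambda)\|$ over plans joining $A_0$ to $A_1$. Such plans exist, by Lemma 3 applied to a Lipschitz function. Their expected lengths are bounded below, so $m>0$.

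The loads of these plans form a convex set. If $\sigma_{\min}$ is the point of least norm in its closure, then $\rho=\sigma_{\min}/m^2$ satisfies the hypothesis of Proposition 6. We obtain $u_n$ with $\|\sigma(u_n)\|\le(1+1/n)/m$.

Every plan for $\mathcal A$ is also a plan for $\mathcal A\cup\{u_n\}$. So Lemma 5 gives $v_n$, compatible with this larger family, with $\|\sigma(v_n)\|\le(1+1/n)m$. This completes the induction.

Each level set of $v_l$ is a continuum joining $A_0$ to $A_1$. By (3) and (2),
$$\langle\sigma(u_k),\sigma(v_l)\rangle\ge1\quad\text{for all }k,l,\qquad\text{while}\qquad\|\sigma(u_n)\|\,\|\sigma(v_n)\|\to1 .$$
Consequently $\|\sigma(u_n)\|$ has a limit $M\in(0,\infty)$. Divide each $u_n$ by $M$ and multiply each $v_n$ by $M$. Then $f_n=(u_n,v_n)$ takes values in $\Pi=[0,1/M]\times[0,M]$, and
$$\|\sigma(u_k)-\sigma(v_l)\|^2\le\|\sigma(u_k)\|^2+\|\sigma(v_l)\|^2-2\to0 .$$
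So both sequences converge in $H$ to one weight $\sigma=(g,a)$, with $\|\sigma\|^2=1=|\Pi|$.

**Step 2: almost injectivity.** Each $f_n$ is onto $\Pi$, because $v_n$ takes all of its values on each level set of $u_n$. By (4),
$$1\le\int_\Pi\#f_n^{-1}(z)\,dz=\int|\det Df_n|\,d\mu+\sum a_{u_n}a_{v_n}\le\langle\sigma(u_n),\sigma(v_n)\rangle\to1 .$$
Since $|\det Df_n|\le|\nabla u_n||\nabla v_n|$, it follows that $|\det Df_n|\to g^2$ in $L^1$. Hence the operator norms $\|Df_n\|$ converge to $g$ in $L^2$, and
$$\int_{f_n^{-1}(E)}g^2\,d\mu\le|E|+o(1)\quad\text{for Borel }E\subset\Pi. \tag{9}$$
Call $z$ *$n$-simple* if $f_n^{-1}(z)$ is a single point $x_n(z)$. After passing to a subsequence, a.e. $z$ is $n$-simple for all large $n$. We shall repeatedly use the following fact.

(∗) *If $I\subset\Pi$ is a horizontal or vertical segment with $n$-simple endpoints, then $f_n^{-1}(I)$ is a continuum. No hypothesis is needed at an endpoint where the line through $I$ leaves $\Pi$.*

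Indeed, suppose that $(t,s)$ is $n$-simple. The closed sets $\{v_n^-\le s\}$ and $\{v_n^+\ge s\}$ cut the continuum $L_t(u_n)$ into two parts with exactly one common point. Both parts are therefore connected. Repeat this at the second endpoint.

**Step 3: the limit map.** Pass to a subsequence along which the graphs of $f_n$ converge in the Hausdorff metric. We show that the limit has exactly one point over each $z\in\Pi$.

For small $r$, take a rectangle around $z$ whose four sides lie at independent uniform distances in $[r,2r]$ from $z$. Let $P$ be its intersection with $\Pi$. The relative boundary $\partial P$ is connected and lies in $E_r=\{\zeta:r\le|\zeta-z|_\infty\le2r\}$. By (∗), $f_n^{-1}(\partial P)$ is a continuum with probability tending to one. By (2) and (9),
$$\mathbb E\,\mathcal H^1(f_n^{-1}(\partial P))\le\frac Cr\int_{f_n^{-1}(E_r)}(|\nabla u_n|+|\nabla v_n|)\,d\mu\le C\mu(f_n^{-1}(E_r))^{1/2}+o(1).$$
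Among $N$ disjoint annuli $E_r$, one has $\mu(f_n^{-1}(E_r))\le\mu(X)/N$ for infinitely many $n$. Taking $N$ large, we find for infinitely many $n$ a rectangle $P$ such that $f_n^{-1}(\partial P)$ lies in a closed set $W$ of arbitrarily small prescribed diameter, with $X\setminus W$ connected.

The boundary of $f_n^{-1}(P)$ lies in $f_n^{-1}(\partial P)$. So $f_n^{-1}(P)$ either lies in $W$ or contains $X\setminus W$. The second case is impossible, since $X\setminus W$ contains non-jump points of both $A_0$ and $A_1$, while $P$ is small.

The limit is therefore the graph of a continuous surjection $q:\Pi\to X$, and
$$\sup\{d(x,q(z)):z\in f_n(x)\}\to0. \tag{10}$$
Since $\partial\Pi\subset f_n(\partial X)$, we get $q(\partial\Pi)\subset\partial X$.

If $V$ is a closed connected neighborhood of $x$, every subsequential limit of the continua $f_n(V)$ lies between $q^{-1}(x)$ and $q^{-1}(V)$. Hence the fibers of $q$ are connected.

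**Step 4: the fibers are squares.** We first show that
$$\operatorname{dist}\big(z,f_k(x_n(z))\big)\to0\quad\text{in measure as }k,n\to\infty. \tag{11}$$
Put $e(s)=\ell_{\sigma(u_k)\vee\sigma(u_n)}(L_s(v_n))-1/M$. Then $e\ge0$ a.e. by (3), and $\int e\,ds\to0$ by (2).

If $z=(t,s)$ is $n$-simple, the point $x=x_n(z)$ cuts $L_s(v_n)$ into continua $L^-$ and $L^+$ meeting $A_0$ and $A_1$, respectively. We have $[0,u_k^-(x))\subset u_k(L^-\setminus\{x\})$ and $[t,1/M]\subset u_n(L^+)$. For a.e. $s$, (3) therefore gives $u_k^-(x)\le t+e(s)$. Likewise $u_k^+(x)\ge t-e(s)$. The same argument applies to $v_k$, which proves (11).

Fix $x\in X$, and restrict to any subsequence along which $f_n(x)$ converges. The limit is a square $Q\subset q^{-1}(x)$ of side $a(x)$.

Suppose that $Q\ne q^{-1}(x)$. Then the fiber contains a nondegenerate continuum $F$ with $\operatorname{dist}(F,Q)>4\delta>0$. By symmetry, assume that its projection $T$ to the first axis has positive length. Select a point $c_t\in F$ over each $t\in T$.

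Given $\varepsilon>0$, choose an open neighborhood $V$ of $x$ with $\|1_{V\setminus\{x\}}\sigma\|<\varepsilon$. Choose $r<\delta$ so that $q$ maps the closed $r$-neighborhood of $F$ into $V$. Let $I_t$ be the vertical segment of points of $\Pi$ within distance $r$ of $c_t$. By (10) and the convergence $f_n(x)\to Q$, for large $n$ we have $f_n^{-1}(I_t)\subset V\setminus\{x\}$ for all $t\in T$.

Let $t$ be uniform in $T$ and $z'$ uniform in $I_t$. By (11), we can fix a large $k$ such that $f_k(x)\subset B(Q,\delta)$ and, for all large $n$,
$$\mathbb P\big(\operatorname{dist}(z',f_k(x_n(z')))<\delta\big)\ge3/4.$$
Next let $z$ be uniform in a much shorter subsegment of $I_t$ around $c_t$. By upper semicontinuity of $f_k$ and (10), we can arrange that $f_k(f_n^{-1}(z))\subset B(Q,\delta)$ for large $n$.

By (∗), with probability at least $1/2$ the set $J=f_n^{-1}([z,z'])$ is then a continuum in $L_t(u_n)\cap(V\setminus\{x\})$ with $\operatorname{diam}f_k(J)\ge\delta$. By (3) and (2),
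$$\tfrac12\delta|T|\le\langle\sigma(u_k)+\sigma(v_k),\,1_{V\setminus\{x\}}\sigma(u_n)\rangle\le3\varepsilon .$$
This is false for small $\varepsilon$. So (i) holds, and $f_n(x)\to q^{-1}(x)$ for every $x$.

**Step 5: area and distortion.** For compact $E\subset\{a=0\}$, (9) and (10) give $\int_Eg^2\,d\mu\le|q^{-1}(E)|$. Together with (i), this gives $\|1_E\sigma\|^2\le|q^{-1}(E)|$ for all Borel $E$. Both sides have total mass one, so (ii) holds.

Put $G=(\kappa/g)\circ q$ at the points outside the nondegenerate squares where $g\circ q>0$, and $G=0$ elsewhere. By (ii) and Lemma 2(a), $\int_{q^{-1}(E)}G^2\le K\mathcal H^2(E)$.

Let $\varphi$ be 1-Lipschitz. For a.e. rectangle $P=[t,t']\times[s,s']$, properties (∗), (10) and (4) give
$$\int_s^{s'}|\varphi(q(t',y))-\varphi(q(t,y))|\,dy\le\liminf_n\int_{f_n^{-1}(P)}|\nabla\varphi\wedge\nabla v_n|\,d\mu .$$
The same holds in the other direction with $u_n$. If $\mathbf n$ is the outer normal of $P$, Minkowski's inequality gives
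$$\Big|\int_{\partial P}(\varphi\circ q)\,\mathbf n\,ds\Big|\le\limsup_n\int_{f_n^{-1}(P)}\kappa\,\|Df_n\|\,d\mu\le\int_{q(P)}\kappa g\,d\mu=\int_PG .$$
So the gradient of the average of $\varphi\circ q$ over translates of a small square is bounded by the corresponding average of $G$. Shrinking the square proves (iii).

**Step 6: compatibility.** Pass to a subsequence with $\sum\|\sigma(u_n)-\sigma\|<\infty$, and likewise for $v_n$. Let $w$ be Lipschitz or in $\mathcal A_0\cup\{u_n,v_n:n\ge1\}$. By (2), $\ell_{|\sigma(u_n)-\sigma|}(L_t(w))\to0$ for a.e. $t$. By (3) and pointwise convergence, for a.e. $t$ all continua $J\subset L_t(w)$ satisfy $\operatorname{diam}u(J)\le\ell_\sigma(J)$.

The level sets of $u$ are images of segments, so they are connected. After rescaling, Lemma 4 shows that $u$ is a potential compatible with this family, and that $\sigma(u)\le\sigma$. Add $u$ to the family and repeat the argument for $v$. ∎

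## 6. Proof of Theorem A

**Lemma 10.** *Let a bounded open set $U\subset\mathbb C$ be partitioned into points and closed axis-parallel squares $Q_i$. Let $Q(z)$ be the element containing $z$. Given $z\in U$ and $M,\varepsilon>0$, there is $\delta>0$ with the following property. Suppose that $F$ is an upper semicontinuous map from $U$ to compact convex subsets of $\mathbb C$, constant on $Q(z)$, such that:*

*(a) $F(P)\subset\operatorname{conv}F(\partial P)$ for closed squares $P\subset U$;*

*(b) there are a function $b\ge0$ and numbers $b_i\ge0$ with $\int_Ub^2+\sum b_i^2\le M$ and*
$$\operatorname{diam}F(I)\le\int_Ib+\sum_{Q_i\cap I\ne\emptyset}b_i$$
*for all segments $I\subset U$ in a.e. horizontal and vertical line.*

*Then $F(B(z,\delta))\subset B(F(z),\varepsilon)$.*

*Proof.* We may assume that $z$ is not interior to $Q(z)$. Let $P_r$ be the square with center $z$ and half-side $r$. For small $r$, the set $J_r=\partial P_r\setminus Q(z)$ is connected.

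Only finitely many squares exceed any given size. So we can choose small radii $r_1>\dots>r_N$ such that the annuli $E_k=\overline{P_{2r_k}\setminus P_{r_k}}$ are disjoint and no square other than $Q(z)$ meets two of them.

For $Q_i$ meeting $E_k$, let $l_i$ be the smaller of $r_k$ and the side of $Q_i$. Then $Q_i$ meets $\partial P_r$ for a set of $r\in[r_k,2r_k]$ of measure at most $l_i$. By disjointness, $\sum l_i^2\le36r_k^2$. The Cauchy–Schwarz inequality gives
$$\frac1{r_k}\int_{r_k}^{2r_k}\operatorname{diam}F(J_r)\,dr\le C\Big(\int_{E_k}b^2+\sum_{Q_i\cap E_k\ne\emptyset,\ Q_i\ne Q(z)}b_i^2\Big)^{1/2}.$$
If $N$ is large, some $r\ge r_N$ therefore has $\operatorname{diam}F(J_r)\le C\sqrt{M/N}<\varepsilon$.

If $Q(z)$ is a point, (a) gives $\operatorname{diam}F(P_r)<\varepsilon$. Otherwise $\overline{J_r}$ meets $Q(z)$. By upper semicontinuity, $F(\partial P_r)$ then lies in the convex set $B(F(z),\varepsilon)$, and by (a) so does $F(P_r)$. Take $\delta=r_N$. ∎

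Call $x\in S$ *ordinary* if $\mathcal H^2(B(x,r))=O(r^2)$. Almost every point is ordinary. The nonconstant curves through an ordinary point have modulus zero. In $\hat{\mathbb C}$, the curves joining two disjoint nondegenerate continua have positive modulus. So every weakly quasiconformal map has a one-point fiber over each ordinary point.

Fix distinct ordinary points $x_0,x_1,p$. Using a homeomorphism of $S\setminus\{p\}$ with the plane, exhaust it by images $X_j$ of concentric closed disks, with $\mu(\partial X_j)=0$ and $x_0,x_1\in X_1$. Put $Y_j=\overline{S\setminus X_j}$, and let $c_j:S\to S/Y_j$ be the metric quotient map collapsing $Y_j$.

**Lemma 11.** *Let $h_n:\hat{\mathbb C}\to S$ send $0,1,\infty$ to $x_0,x_1,p$, and let $G_n$ satisfy the integral bound in (1) for $h_n$. Suppose that for each $j$ and all large $n$, the map $c_j\circ h_n$ is a continuous monotone surjection, and the rest of (1) holds for those $\varphi$ that are constant on $Y_j$. Then a subsequence converges uniformly to a weakly $K$-quasiconformal map.*

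*Proof.* Fix $j$ and a point $z$. The Courant–Lebesgue lemma gives a circle around $z$, of radius in $[\delta,\sqrt\delta]$, whose image under $c_j\circ h_n$ has diameter at most $C/\sqrt{\log(1/\delta)}$. This image lies in a small closed Jordan region $W$. The preimage of the complement of $W$ is connected, misses the circle, and contains two of $0,1,\infty$. So the inside of the circle maps into $W$. This proves equicontinuity.

Since $\operatorname{diam}Y_j\to0$, a diagonal subsequence converges uniformly to a continuous surjection $h$. Uniform limits of monotone surjections between spheres are monotone. Hence each $c_j\circ h$ is monotone, and so is $h$.

Let $G$ be a weak limit of the $G_n$. Every 1-Lipschitz function is a uniform limit of 1-Lipschitz functions that are constant near $p$, so the gradient bound passes to the limit. If $E\subset V$ with $E$ compact and $V$ open, then
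$$\int_{h^{-1}(E)}G^2\le\liminf_n\int_{h_n^{-1}(V)}G_n^2\le K\mathcal H^2(V).$$
This proves (1). ∎

In this situation, the fibers $h_n^{-1}(x)$ over a point $x\ne p$ converge to $h^{-1}(x)$ in the Hausdorff metric, provided that the following condition holds.

(†) *For each $\varepsilon>0$, some neighborhood $V$ of $x$ satisfies $h_n^{-1}(V)\subset B(h_n^{-1}(x),\varepsilon)$ for all large $n$.*

Indeed, $h^{-1}(x)\subset h_n^{-1}(V)$ for large $n$, and every limit point of the sets $h_n^{-1}(x)$ lies in $h^{-1}(x)$. Note also that if $p\notin\bar V$, then the sets $h_n^{-1}(V)$ are uniformly bounded in $\mathbb C$ for large $n$.

**First limit: squares on the sphere.** Apply Theorem 9 successively to $X_1,X_2,\dots$. At stage $j$, let $\mathcal A_0$ consist of the coordinate potentials $u^i,v^i$ with $i<j$. Let $q_j$ be the resulting map.

Precompose $q_j$ with a similarity so that $0,1$ map to $x_0,x_1$, and extend it by the value $p$ outside its rectangle. Call the result $h_j$. Scale its weight $\sigma^j=(g^j,a^j)$ accordingly, so that $\|1_E\sigma^j\|^2=|h_j^{-1}(E)|$ for $E\subset X_j$.

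For $j>i$, the preimage $h_j^{-1}(Y_i)$ is connected and contains a neighborhood of the closed exterior of the rectangle. So Lemma 11 applies and gives a weakly $K$-quasiconformal limit $h'$. We may assume that the directions of the squares converge.

Let $x\ne p$. Choose $i$ and an open neighborhood $V$ of $x$ with $\bar V\subset\operatorname{int}X_i$. Write $q=q_i$, with unscaled weight $(g,a)$. Put $U=q^{-1}(V)$ and $F_j=h_j^{-1}\circ q$ for $j>i$. We check the hypotheses of Lemma 10.

The map $F_j$ is constant on the fibers of $q$. Since $q$ is monotone, $q(P)\setminus q(\partial P)$ is open. Hence $\partial F_j(P)\subset F_j(\partial P)$, which gives (a).

By compatibility and (3), all segments $I$ in a.e. horizontal or vertical line satisfy
$$\operatorname{diam}F_j(I)\le2\,\ell_{\sigma^j}(q(I)).$$
Put $b=2(g^j/g)\circ q$ at the points outside the squares where $g\circ q>0$, and $b=0$ elsewhere. Give the square $q^{-1}(y)$ the number $2a^j(y)$. By (2) and Theorem 9(ii) and (iv), for Borel $T$ and rational $s<s'$,
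$$2\int_T\int_{q(\{t\}\times[s,s'])}g^j\,d\lambda\,dt\le2\int_{q(T\times[s,s'])}g^jg\,d\mu=\int_{T\times[s,s']}b .$$
This gives the inequality in (b) on a.e. vertical line, and horizontal lines are treated in the same way. The total energy in (b) is at most $4\|1_V\sigma^j\|^2=4|h_j^{-1}(V)|$, which is bounded.

Lemma 10 and compactness of $q^{-1}(x)$ now give (†). So the fibers of $h'$ are points and mutually parallel squares $Q_1,Q_2,\dots$. These squares avoid $0,1,\infty$, because $x_0,x_1,p$ are ordinary.

**Second limit: disks.** By Koebe's theorem for finitely connected domains, there is a conformal map $\phi_n$, fixing $0,1,\infty$, from $\hat{\mathbb C}\setminus\bigcup_{i\le n}Q_i$ onto the complement of disjoint closed disks $D_{i,n}$. Define $h_n=h'\circ\phi_n^{-1}$ off the disks and $h_n=h'(Q_i)$ on $D_{i,n}$.

This map is continuous and monotone. It satisfies (1), by conformal invariance and the removability of circles for continuous Sobolev functions. If there are only finitely many squares, we are done. Otherwise Lemma 11 gives a weakly $K$-quasiconformal limit $h$.

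Let $x\ne p$, let $V$ be a small neighborhood of $x$, and put $U=h'^{-1}(V)$. Put $F_n=D_{i,n}$ on $Q_i$ for $i\le n$, and $F_n=\phi_n$ elsewhere. For large $n$, the map $F_n$ is constant on $h'^{-1}(x)$.

Use axes parallel to the squares. Condition (a) of Lemma 10 holds because $\partial F_n(P)\subset F_n(\partial P)$. Condition (b) holds with $b=|\phi_n'|$ and $b_i=\operatorname{diam}D_{i,n}$ for $i\le n$, both extended by zero. The total energy is at most $(4/\pi)|h_n^{-1}(V)|$, which is bounded.

So (†) holds again, and $h^{-1}(x)$ is a Hausdorff limit of points or round disks. The fiber over $p$ is a point. This proves Theorem A. ∎

## 7. Proof of Corollary B

Let $D\subsetneq\hat{\mathbb C}$ be a domain with complement $E$. Consider the length pseudometric with density $\omega=\operatorname{dist}(\cdot,E)^2$ relative to the spherical metric. Let $h_0:\hat{\mathbb C}\to S$ be the associated metric quotient.

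Two points in one component of $E$ are joined by a path of length $O(1/\delta)$ that stays within distance $O(\delta)$ of $E$. They are therefore identified. Distinct components are separated by compact subsets of $D$, so nothing else is identified. By Moore's theorem, $S$ is a sphere.

The set $h_0(E)$ is covered by $O(\delta^{-2})$ sets of diameter $O(\delta^3)$, so it has zero area. On $D$ the metric is locally conformal. Thus $\mathcal H^2(S)<\infty$, and (1) holds with $G=\omega$ and $K=1$.

Let $h$ be given by Theorem A with $K=1$. All points of $h_0(D)$ are ordinary. So $\phi=h_0^{-1}\circ h$ is a homeomorphism from $D'=h^{-1}(h_0(D))$ onto $D$. It satisfies $\operatorname{mod}\Gamma\le\operatorname{mod}\phi\Gamma$ for all $\Gamma$, so it is conformal or anticonformal.

Since $h_0(E)$ is totally disconnected, the complementary components of $D'$ are fibers of $h$. They are therefore points or round disks. Reflect $D'$ if necessary. ∎
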